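# Fully Dynamic Shortest-Path Trees Need Super-Polylogarithmic Stretch or Recourse

Claude

*Autonomous unpublished manuscript*

## Abstract

We study *approximate shortest-path trees* in an $n$-vertex graph that changes by edge insertions and deletions. The aim is to keep both the *stretch* of the tree and its *recourse* (the number of tree edges changed per update) small. We prove, unconditionally, that they cannot both be polylogarithmic against an adaptive adversary: one of them is at least $2^{\Omega(\log^{1/3} n)}$, even in sparse unweighted graphs. The same bound holds for low-diameter trees, and for min-ratio cycle data structures that report their cycles through dynamic forests, as those behind almost-linear time flow algorithms do. All three results follow from one lower bound for algorithms that build an approximate $s$–$t$ path by concatenating stored walks.

## 1. Introduction

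A shortest-path tree is the standard way of representing routes from a source $s$ in a graph $G$. Such trees are fragile: one new edge can force a large part of the tree to change. It is therefore natural to settle for an *$\alpha$-approximate* shortest-path tree, that is, a spanning tree $T$ with $d_T(s,v)\le \alpha\cdot d_G(s,v)$ for every vertex $v$.

Two closely related objects appear in modern graph algorithms. A *low-diameter tree* has diameter at most $\alpha$ times that of $G$. An *approximate min-ratio cycle*, in a graph whose edges have lengths and gradients, is a cycle whose gradient per unit length is within a factor $\alpha$ of the most negative possible. Maintaining such a cycle is the central subroutine of the almost-linear time algorithms for maximum flow and minimum-cost flow [CKL+22, CKL+24].

**The dynamic setting:** The graph undergoes a sequence of *updates*, each inserting or deleting one edge. We measure an algorithm by (I) its *stretch* $\alpha$, (II) its *update time*, and (III) its *recourse*, the number of changes to its tree per update. When the tree is maintained explicitly, a lower bound on the recourse is also one on the update time. An *adaptive* adversary may choose each update after seeing the previous outputs, as an optimization method calling the data structure does. An *oblivious* adversary fixes all updates in advance.

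**The state-of-the-art for dynamic paths in trees:** Kyng, Meierhans and Probst Gutenberg [KMP24] deterministically maintain a low-diameter tree, embedded into $G$, with stretch and amortized update time $m^{o(1)}$, where $m$ is the number of edges. Chen et al. [CKL+24] obtain the same guarantees for min-ratio cycles, which they report through dynamic forests. In both works the overhead has the form $2^{\log^{c} m}$ for a constant $c<1$. It comes from a hierarchy in which losses multiply from one level to the next.

Overheads of this kind have been removed for other problems, most recently for worst-case dynamic minimum spanning trees [MPY26]. Removing it for min-ratio cycles would be a natural route to near-linear time maximum flow. Known lower bounds do not stand in the way. The conditional bounds for dynamic distances [HKNS15, ABKZ22] concern constant stretch, and the cell-probe bound for connectivity [PD06] is logarithmic. This raises the following question.

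> **Q: Can approximate shortest-path trees, low-diameter trees or min-ratio cycles be maintained in dynamic forests, against an adaptive adversary, with polylogarithmic stretch and polylogarithmic recourse?**

**Our contribution:** We show that the answer is no for all three problems.

**Theorem 1.1 (informal).** *For each of these problems, an algorithm with stretch $\alpha$ and amortized recourse $r$ against adaptive adversaries has $\max\{\alpha,r\}\ge 2^{\Omega(\log^{1/3}n)}$. If $r$ is polylogarithmic, then $\alpha\ge 2^{\Omega(\log n/(\log\log n)^2)}$.*

To our knowledge, this is the first lower bound that rules out polylogarithmic stretch with polylogarithmic recourse for any of the three problems. It uses no hardness assumption and allows unlimited computation, space and preprocessing. It shows that the form $2^{\log^c m}$ of the known overheads is unavoidable, although it does not determine the best $c$.

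The theorem concerns algorithms that maintain paths, and not those that only report numerical distance estimates. It is also not a lower bound for maximum flow, since a flow algorithm may exploit the particular update sequences that it generates.

**Related work:** Distance estimates can be maintained deterministically with stretch $2^{\mathrm{poly}(1/\epsilon)}$ and update time $n^\epsilon$ [HLS24]. Against oblivious adversaries, subpolynomial stretch and update time are known for low-stretch spanning trees [FG19, CZ20] and for probabilistic tree embeddings [FGH21]. Appendix A compares some of these results with ours.

Our model is in the tradition of semigroup lower bounds for range queries [Fre81, Yao85] and path-comparison lower bounds for shortest paths [KKP93]. The idea of a recursive graph in which a path must either pay for many pieces or take a detour comes from the hopset lower bounds of Abboud, Bodwin and Pettie [ABP18]. Their graphs are static and grow doubly exponentially with the depth of the recursion. Ours are rewired over time, which keeps them much smaller. We use the top trees of [AHLT05] to pass from forests to our model.

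### 1.1 Technical Overview

**From trees to walks:** Dynamic tree data structures assemble any path of a forest from $O(\log n)$ stored pieces. We therefore forget about forests and consider any algorithm that stores walks, pays one unit to concatenate two of them, and must always hold a short $s$–$t$ walk.

**A single gadget:** We build a switching network of depth $k$ from *boxes* with $p=2^{k/2}$ ports on each side. The shortest route between two chosen ports, called a *lane*, passes through $2^k=p^2$ bottom boxes. A walk that is at most $5/4$ times longer must follow at least half of the lane.

With only $O(pk)$ updates we can *reset* the gadget, by rewiring a random chain of boxes and choosing new ports. We show that a stored way through a bottom box lies on only $O(1)$ lanes in expectation before it is destroyed. Following lanes thus costs $\Omega(p^2)$ concatenations per reset, which is $\Omega(p/k)$ per update. An algorithm that cannot afford this loses a factor $5/4$.

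**Making the loss compound:** We replace each bottom edge of the gadget by another gadget, and repeat this for $L$ levels. Whenever the reported walk crosses some gadget almost optimally, the adversary resets that gadget. The algorithm either pays for all these resets or loses a factor $5/4$ at every level. A gadget has size $2^{O(k^2)}$, so we can take $L=\Theta(\log n/k^2)$. This gives our main theorem.

**Theorem 1.2.** *There is a constant $c>0$ such that every concatenation algorithm with stretch $\alpha$ and amortized cost $r$ against adaptive adversaries satisfies*
$$\alpha\ \ge\ c\cdot 2^{\,c\log n/\log^2(r\log n)}.$$
*This holds on unweighted graphs with at most $2n$ edges, even if the stretch is measured against $\mathrm{diam}(G)$ instead of $d_G(s,t)$.*

An oblivious adversary does not know which gadget to reset. It can instead reset all of them periodically, provided that deeper gadgets are much larger. This still rules out constant stretch.

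**Theorem 1.3.** *For every constant $\alpha$ there is a $\delta>0$ such that, for large $n$, every concatenation algorithm with stretch $\alpha$ against oblivious adversaries has amortized cost at least $2^{\log^\delta n}$. The last sentence of Theorem 1.2 applies here too.*

Finally, we return to forests. The following is the formal version of Theorem 1.1.

**Theorem 1.4.** *The bounds of Theorems 1.2 and 1.3 hold, with smaller $c$ and $\delta$, for the approximation ratio $\alpha$ and amortized recourse $r$ of every forest-based algorithm for (i) approximate shortest-path trees, (ii) low-diameter trees, or (iii) min-ratio cycles.*

### 1.2 Preliminaries and Notations

Graphs are undirected and have $n\ge4$ vertices, two of which are the fixed vertices $s$ and $t$. Logarithms are in base $2$, and $[p]=\{1,\dots,p\}$. An insertion always creates a *new* edge, even if an earlier edge had the same endpoints. An edge is *present* from its insertion until its deletion. A walk *contains* another walk if the latter, or its reverse, is a contiguous part of it.

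**Definition 1.5 (Concatenation Algorithm).** A concatenation algorithm keeps a *store* of walks. Each edge enters the store when it appears, and the store is closed under reversal. The only other way to add a walk is to *concatenate* two stored walks, the first ending where the second begins. Initially, and after each update that leaves $G$ connected, the algorithm names its *answer*: a stored $s$–$t$ walk whose edges are all present.

Only concatenations are charged, and those made before the first update are free. One may think of the edges as carrying labels from a non-commutative semigroup, with the algorithm having to compute the product along its answer.

An algorithm has *stretch* $\alpha\ge1$ if each answer has length at most $\alpha\cdot d_G(s,t)$ with probability at least $1/2$. By Markov's inequality, this covers expected stretch $\alpha/2$. It has *amortized cost* $r\ge1$ if the first $N$ updates take at most $rN+N_0$ concatenations in expectation, where $N_0$ depends only on $n$. Our adaptive adversary sees only the answers, and never the store.

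**Definition 1.6 (Forest-Based Algorithm).** A forest-based algorithm maintains a forest $F$ with $n^{O(1)}$ nodes, each mapped to a vertex of $G$. Each edge of $F$ either joins two nodes with the same image, or is mapped to a present edge between the images of its endpoints. A walk is reported as a list of *pieces*, each being a path of $F$ or a single edge of $G$. The *recourse* counts insertions and deletions of edges of $F$, together with reported pieces, and is amortized as above.

A spanning forest of $G$ is the simplest example. The definition also allows many forests at once, and many copies of each vertex.

## 2. Our Lower Bound (Theorem 1.2)

We first describe the graph and the operation that our adversaries apply to it. We then bound how often an algorithm can cross a gadget almost optimally. The resulting Lemma 2.6 is used again in Section 3.

### 2.1 The Graph

Fix $L\ge1$ and even integers $k_1,\dots,k_L\ge2$. Let $p_i=2^{k_i/2}$ and $K=2^{k_1+\dots+k_L}$. When the level $i$ is clear, we write $k$ and $p$ for $k_i$ and $p_i$.

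A *gadget* has two vertices called its *ports*. A gadget of level $0$ is a single edge. A gadget of level $i\ge1$ is built from *boxes* of heights $0,\dots,k$. Each box has $p$ left ports and $p$ right ports, indexed by $[p]$, and each port meets exactly one edge of the box, its *connector*.

- **A box of height $0$**, or *leaf*, has further vertices $u_1,\dots,u_p,v_1,\dots,v_p$. Connectors join left port $a$ to $u_a$ and right port $b$ to $v_b$. For every $(a,b)\in[p]^2$, there is a separate gadget of level $i-1$ with ports $u_a$ and $v_b$, called a *slot*.
- **A box of height $h\ge1$** has $2p$ *children* $A_1,\dots,A_p,B_1,\dots,B_p$, which are boxes of height $h-1$. Right port $b$ of $A_a$ is identified with left port $a$ of $B_b$. The box has a *setting* $(x,y)\in[p]^p\times[p]^p$. Connectors join its left port $a$ to left port $x_a$ of $A_a$, and its right port $b$ to right port $y_b$ of $B_b$.
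- **A gadget of level $i$** consists of one box of height $k$, its *root*, and a *selected pair* $(a^\star,b^\star)\in[p]^2$. Two connectors join the ports of the gadget to left port $a^\star$ and right port $b^\star$ of the root, respectively.

A box or gadget includes everything nested inside it, and meets the rest of the graph only in its ports. The leaves and slots *of* a level-$i$ gadget are those introduced at level $i$.

The graph $G$ is one gadget of level $L$ with ports $s$ and $t$. The initial settings and selected pairs are arbitrary. The following estimates are proved in Appendix B.

**Lemma 2.1.** *The graph $G$ is connected and $\mathrm{diam}(G)\le100K$. Its numbers of vertices, edges and slots are each at most $2^{3\sum_ik_i^2}$. The number $M_i$ of gadgets of level $i$ is at most $2^{\frac32\sum_{j>i}k_j^2}$.*

We always choose parameters with $3\sum_i k_i^2\le\log n$, and pad $G$ to $n$ vertices with pendant vertices attached to $s$. The diameter bound remains valid, and there are at most $2n$ edges.

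**Lanes:** A *crossing* is a triple $(Y,a,b)$, where $Y$ is a leaf and $a,b\in[p]$. For a box $X$ and $a,b\in[p]$, define $\mathrm{lane}(X,a,b)=\{(X,a,b)\}$ if $X$ is a leaf, and otherwise
$$\mathrm{lane}(X,a,b)=\mathrm{lane}(A_a,x_a,b)\ \cup\ \mathrm{lane}(B_b,a,y_b).\tag{1}$$
A lane of a box of height $h$ has $2^h$ crossings. The *selected lane* of a gadget is the lane of its root for $(a^\star,b^\star)$.

**Traversals:** A *traversal* of a box or gadget $X$ is a walk inside $X$ between two different ports of $X$, with no port of $X$ as an interior vertex. A traversal of a leaf $Y$ between left port $a$ and right port $b$ *realizes* the crossing $(Y,a,b)$.

Let $g$ be a gadget of level at least $1$. The *size* of a traversal of $g$, or of one of its boxes, is the number of traversals of slots of $g$ that it contains, counted with multiplicity. A traversal of $g$ is *tight* if its size is at most $\frac54\cdot2^k$.

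### 2.2 Resetting a Gadget

Our adversaries change the graph only through the following procedure, one call at a time.

**$\texttt{Reset}(g)$:**

1. Choose a leaf of $g$ uniformly at random. We say that this leaf and its $k$ ancestor boxes in $g$ are *renewed*.
2. Draw a setting for each renewed box of positive height, and a selected pair for $g$, all uniformly and independently.
3. Delete the $2p$ connectors of each renewed box and the two connectors of $g$. Then insert new connectors according to the new choices.

The connectors of the renewed leaf keep their endpoints, but they are new edges. A reset at level $i$ consists of exactly
$$U_i:=4p(k+1)+4\le7pk$$
updates. The resets of $g$ divide time into *phases* of $g$, with a new phase starting at the moment a reset begins. The *configuration* of a phase consists of the connectors, settings and selected pair of $g$ and its boxes once that reset is complete. The first phase has the initial configuration.

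### 2.3 Analysis

We first show that a short answer must follow much of some selected lane, and then that doing so is expensive. In Lemmas 2.2 and 2.3, no reset is in progress and all walks consist of present edges.

**Short walks follow lanes:** The basic fact is that any detour inside a box costs a factor $3/2$.

**Lemma 2.2.** *Let $W$ be a traversal of size $\sigma$ of a box $X$ of height $h$. Then $\sigma\ge2^h$. If $W$ joins left port $a$ and right port $b$, then it contains traversals realizing at least $3\cdot2^h-2\sigma$ crossings of $\mathrm{lane}(X,a,b)$.*

*Proof.* We use induction on $h$. If $h=0$, then $W$ passes between two different vertices among the $u_a$ and $v_b$, so $\sigma\ge1$. In the case of the second statement, $W$ itself realizes the only crossing of the lane, and $1\ge3-2\sigma$.

Let $h\ge1$. The first and last edges of $W$ are connectors of $X$, and all other edges lie in children of $X$. Remove these two edges, cut the rest at every visit to a port of a child, and discard the closed parts. What remains is a sequence of traversals of children, each starting where the previous one ends.

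Each port of $X$ is attached to a vertex that belongs to only one child, and different ports are attached to different children. The sequence therefore has at least two members, which gives $\sigma\ge2\cdot2^{h-1}$.

Now suppose that $W$ joins left port $a$ and right port $b$. If the sequence has three or more members, then $\sigma\ge3\cdot2^{h-1}$, and the claimed bound is not positive. Otherwise it consists of a traversal of $A_a$ and a traversal of $B_b$, which meet at the unique common vertex of these boxes. Their port pairs are then $(x_a,b)$ and $(a,y_b)$. If their sizes are $\sigma_1$ and $\sigma_2$, then by (1) and induction they realize at least
$$(3\cdot2^{h-1}-2\sigma_1)+(3\cdot2^{h-1}-2\sigma_2)\ \ge\ 3\cdot2^h-2\sigma$$
crossings of the lane. ∎

**Lemma 2.3.** *(a) A tight traversal of a gadget contains traversals realizing at least $p^2/2$ crossings of its selected lane.*

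*(b) If $100\alpha<(5/4)^L$, then every $s$–$t$ walk of length at most $\alpha\cdot\mathrm{diam}(G)$ contains a tight traversal of some gadget.*

*Proof.* (a) Remove the first and last edge, cut at the ports of the root, and discard the closed parts. This leaves a sequence of traversals of the root leading between left port $a^\star$ and right port $b^\star$. Each has size at least $2^k$, so tightness implies that there is only one. By Lemma 2.2, it realizes at least $3\cdot2^k-\frac52\cdot2^k=p^2/2$ crossings of the selected lane.

(b) Suppose that the walk contains no tight traversal. It contains a traversal of the gadget of level $L$. For $i\ge1$, each traversal of level $i$ in it contains more than $\frac54\cdot2^{k_i}$ traversals of level $i-1$, in disjoint positions of the walk. Its length is therefore more than $(5/4)^LK>100\alpha K\ge\alpha\cdot\mathrm{diam}(G)$. ∎

**Following lanes is expensive:** A *token* is a pair consisting of a left connector and a right connector of the same leaf, where both are initial edges or both were inserted by the same reset. A token determines a crossing, and it belongs to the gadget and level of its leaf.

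A token is *made* when, for the first time, a stored walk contains a traversal of the leaf with these two end edges. We regard all tokens of initial edges as made before the first update. There is one of these for each slot, so there are at most $n$.

**Lemma 2.4.** *A concatenation makes at most one token of each level.*

*Proof.* Suppose that concatenating $W_1$ and $W_2$ makes a token of level $i$. The corresponding traversal is contained in $W_1W_2$ but in neither $W_1$ nor $W_2$, so it includes the last edge of $W_1$. This edge lies in at most one leaf of level $i$. The traversal is then determined, since it extends from this position in both directions up to the first visit to a port of that leaf. ∎

A token of $g$ is *useful* in a phase of $g$ if both of its edges belong to the configuration of that phase and its crossing lies on the selected lane. The next lemma limits how much an algorithm gains by making tokens in advance or by reusing them.

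**Lemma 2.5.** *Condition on the entire history up to the moment a token is made. The expected number of phases, from the current one onward, in which it is useful is at most $3$.*

*Proof.* Let the token belong to $g$. Let $Y_0$ be its leaf, and let $Y_h$ be the ancestor of $Y_0$ of height $h$.

We may draw the random choices for all resets of $g$ in advance, as an infinite sequence of independent entries, revealing one entry per reset. Given the history, the unrevealed entries are still independent and have their original distribution. The adversary decides only when, and whether, they are used. It therefore suffices to count useful phases along the whole infinite sequence. The current phase contributes at most $1$.

For $m\ge1$, let $J_m$ be the least $h$ such that $Y_h$ is renewed by one of the next $m$ resets. Every reset renews $Y_k$, so $J_m\le k$. If $J_m=0$, the edges of the token are gone, and it is not useful in the $m$-th subsequent phase.

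Condition on the leaves chosen by all future resets, and suppose that $J_m=j\ge1$. In the $m$-th subsequent phase, the settings of $Y_j,\dots,Y_k$ and the selected pair are uniform, mutually independent, and independent of the settings of $Y_1,\dots,Y_{j-1}$.

By (1) and induction on $h$, at most one lane of $Y_h$ contains the crossing of the token. Indeed, suppose that it lies on the lane of $Y_{h-1}$ for the pair $(a',b')$.

- If $Y_{h-1}$ is the child $A_a$ of $Y_h$, it lies on a lane of $Y_h$ only if $x_a=a'$, and that lane is the one for $(a,b')$.
- If $Y_{h-1}$ is the child $B_b$ of $Y_h$, it lies on a lane of $Y_h$ only if $y_b=b'$, and that lane is the one for $(a',b)$.

Reveal the settings from the bottom up. At each height $h=j,\dots,k$, the required equality holds with probability $1/p$. The selected pair is then the right one with probability $1/p^2$. So the token is useful in this phase with probability at most $p^{-(k-j+1)}\cdot p^{-2}$.

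The number of $m$ with $J_m=j$ is at most the number of resets before the first one that renews $Y_{j-1}$. Each reset renews $Y_{j-1}$ with probability $(2p)^{-(k-j+1)}$, so this number has expectation at most $(2p)^{k-j+1}$. The expected number of useful phases is thus at most
$$1+\sum_{j=1}^k\frac{(2p)^{k-j+1}}{p^{k-j+1}\cdot p^2}\ \le\ 1+\frac{2^{k+1}}{p^2}\ =\ 3.\qquad∎$$

Call a phase of $g$ *tight* if some answer given during it, while no reset is in progress, contains a tight traversal of $g$.

**Lemma 2.6.** *Suppose that the adversary performs resets totalling $N$ updates, choosing each gadget to reset as a function of the past. Against an algorithm of amortized cost $r$, the expected total number of tight phases of gadgets of level $i$ is at most*
$$\frac{6\,(rN+N_0+n)}{p_i^2}.$$

*Proof.* Count the pairs consisting of a token of level $i$ and a phase of its gadget such that the token is useful in the phase and is made before the phase ends.

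An answer is a stored walk of present edges. By Lemma 2.3(a), every tight phase therefore accounts for at least $p_i^2/2$ pairs.

By Lemma 2.4, the expected number of tokens of level $i$ that are ever made is at most $rN+N_0+n$. Applying Lemma 2.5 to each token at the moment it is made, the expected number of pairs is at most $3(rN+N_0+n)$. ∎

### 2.4 Proof of Theorem 1.2

Let $k\ge2$ be the least even integer with
$$p=2^{k/2}>84\,k\,r\log n,$$
so that $k=O(\log(r\log n))$. Let $L=\lfloor\log n/(3k^2)\rfloor$. We show that $\alpha\ge(5/4)^L/100$, which implies the theorem. This is trivial if $L=0$. Otherwise, build $G$ with $k_1=\dots=k_L=k$, and suppose that $100\alpha<(5/4)^L$.

The adversary plays $R$ rounds. In each round it inspects the current answer. If the answer contains a tight traversal of some gadget, it resets one such gadget. If not, it resets the gadget of level $L$. Each round has the same number of updates, which is at most $7pk$.

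By Lemma 2.3(b), the first case occurs in each round with probability at least $1/2$. Each time it occurs, the reset ends a tight phase, so different rounds give different tight phases. Summing Lemma 2.6 over all levels gives
$$\frac R2\ \le\ \frac{6L\,(7pkrR+N_0+n)}{p^2}.$$
Dividing by $R$ and letting $R$ grow, we get $p\le84\,Lkr\le84\,kr\log n$. This contradicts the choice of $k$. ∎

## 3. Handling Oblivious Adversaries (Theorem 1.3)

We now reset the gadgets on a fixed schedule that gives every level the same share of the updates. Lower levels have more gadgets, so we compensate by making those gadgets larger.

**The parameters:** Fix a constant $L$ with $(5/4)^L>100\alpha$. Let $\kappa$ be the largest even integer with $(12\kappa)^{2^L}\le\log n$. For large $n$, we have $\kappa\ge6$ and $\kappa=\Theta((\log n)^{2^{-L}})$. Set
$$k_L=\kappa,\qquad k_i=12k_{i+1}^2\quad\text{for }1\le i<L.$$
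Then $3\sum_ik_i^2\le(12k_1)^2=(12\kappa)^{2^L}\le\log n$, so the graph fits into $n$ vertices.

By Lemma 2.1, $M_i\le2^{3k_{i+1}^2}=2^{k_i/4}$ for $i<L$, and $M_L=1$. The function $z\,2^{-z/4}$ is decreasing for $z\ge6$, so for every $i$,
$$\frac{M_ik_i}{p_i}\ \le\ k_i2^{-k_i/4}\ \le\ \kappa\,2^{-\kappa/4}.\tag{2}$$

**The adversary:** Let $\tau_i=M_iU_i$, and let $R$ be a common multiple of $\tau_1,\dots,\tau_L$. In round $\tau=0,\dots,R-1$, the adversary resets all gadgets of each level $i$ for which $\tau_i$ divides $\tau$. This takes exactly $LR$ updates in total. The sequence is random but independent of the algorithm, so the algorithm's guarantees apply to it.

**The analysis:** By Lemma 2.3(b), the answer at the end of each round contains a tight traversal with probability at least $1/2$. A phase of a gadget of level $i$ includes the ends of at most $\tau_i$ rounds. Lemma 2.6 therefore gives
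$$\frac R2\ \le\ \sum_{i=1}^L\tau_i\cdot\frac{6\,(rLR+N_0+n)}{p_i^2}.$$
Divide by $R$ and let $R$ grow. Using $\tau_i\le7M_ip_ik_i$ and (2), we obtain $\frac12\le42\,rL^2\kappa\,2^{-\kappa/4}$. Hence
$$r\ \ge\ \frac{2^{\kappa/4}}{84L^2\kappa},$$
which proves Theorem 1.3 with $\delta=2^{-L-1}$. ∎

## 4. From Walks to Forests (Theorem 1.4)

### 4.1 Simulating Dynamic Forests

We use the following result as a black box. A *top tree* represents a tree by a hierarchy of subtrees called *clusters*. Each cluster has at most two *boundary nodes*, and is either a single edge or the *join* of two smaller clusters. If a join has two boundary nodes, the path between them is either the corresponding path of one of the two joined clusters, or the concatenation of both such paths.

**Lemma 4.1 ([AHLT05]).** *Top trees for a dynamic forest on $N$ nodes can be maintained using $O(\log N)$ joins and splits per edge insertion, edge deletion or $\texttt{expose}(u,v)$. The last operation makes two given nodes $u,v$ of a tree the boundary nodes of its root cluster.*

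**Lemma 4.2.** *A forest-based algorithm with amortized recourse $r$ that reports $s$–$t$ walks can be simulated by a concatenation algorithm with the same answers and amortized cost $O(r\log n)$.*

*Proof.* Maintain top trees for $F$. For each cluster with two boundary nodes, keep in the store the image in $G$ of the path between them. For a single edge of $F$, this image is an edge of $G$ or is empty. A join takes at most one concatenation, and a split takes none. Each change to $F$ thus costs $O(\log n)$ concatenations.

To produce an answer, expose the endpoints of each piece that is a path of $F$, and concatenate all the pieces. This costs $O(\log n)$ concatenations per piece. ∎

### 4.2 Proof of Theorem 1.4

For each problem, we extract an $s$–$t$ walk with stretch $O(\alpha)$ and few pieces. Lemma 4.2 and Theorems 1.2 and 1.3 then give the result, since the extra factor $O(\log n)$ in the cost only affects $c$ and $\delta$.

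**Shortest-path trees:** Report the tree path from $s$ to $t$. It is a single piece of length at most $\alpha\cdot d_G(s,t)$.

**Low-diameter trees:** Here we require that, whenever $G$ is connected, $F$ has a tree whose nodes cover all vertices of $G$ and whose paths have images of length at most $\alpha\cdot\mathrm{diam}(G)$. Report the path between a node mapped to $s$ and a node mapped to $t$. This suffices because our lower bounds allow the stretch to be measured against the diameter.

**Min-ratio cycles:** Here each edge has a length, an orientation and a gradient. The *ratio* of a closed walk is the signed sum of its gradients divided by its total length. The algorithm must report, in pieces, a closed walk with ratio at most $\mathrm{OPT}/\alpha$, where $\mathrm{OPT}<0$ is the minimum ratio.

Give every edge of $G$ length $1$ and gradient $0$. Add a permanent edge $e^\star$, oriented from $t$ to $s$, with length $1$ and gradient $-1$. Writing $d=d_G(s,t)$, we have $\mathrm{OPT}\le-1/(d+1)$.

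Suppose that the reported walk uses $e^\star$ forwards $f$ times and backwards $b$ times, and let $\mu=f-b$. The approximation guarantee implies that $\mu\ge1$ and that the walk has length at most $\alpha\mu(d+1)$.

In the cyclic order of the uses of $e^\star$, at least $f-b=\mu$ forward uses are followed by another forward use. Between two such uses lies an $s$–$t$ walk in $G$, and these walks occupy disjoint positions. One of them therefore has length at most $\alpha(d+1)\le2\alpha d$. It consists of parts of the reported pieces, and has at most one more piece than the closed walk. We report this walk, and omit from $F$ the edges mapped to $e^\star$. ∎

## Conclusions and Future Work

Against adaptive adversaries, polylogarithmic stretch and recourse cannot be achieved together for shortest-path trees, low-diameter trees or forest-based min-ratio cycles. We do not know whether $1/3$ is the right exponent. Against oblivious adversaries, our bound rules out only constant stretch, and polylogarithmic stretch with polylogarithmic recourse remains possible. It would also be interesting to extend the lower bound to algorithms that may subtract stored values, or that only report distance estimates.

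## References

- **[ABKZ22]** A. Abboud, K. Bringmann, S. Khoury, O. Zamir. Hardness of approximation in P via short cycle removal: cycle detection, distance oracles, and beyond. STOC 2022.
- **[ABP18]** A. Abboud, G. Bodwin, S. Pettie. A hierarchy of lower bounds for sublinear additive spanners. SIAM J. Comput., 2018.
- **[AHLT05]** S. Alstrup, J. Holm, K. de Lichtenberg, M. Thorup. Maintaining information in fully dynamic trees with top trees. ACM Trans. Algorithms, 2005.
- **[CKL+22]** L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
- **[CKL+24]** L. Chen, R. Kyng, Y. P. Liu, S. Meierhans, M. Probst Gutenberg. Almost-linear time algorithms for incremental graphs: cycle detection, SCCs, $s$-$t$ shortest path, and minimum-cost flow. STOC 2024. arXiv:2311.18295.
- **[CZ20]** S. Chechik, T. Zhang. Dynamic low-stretch spanning trees in subpolynomial time. SODA 2020.
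- **[FG19]** S. Forster, G. Goranci. Dynamic low-stretch trees via dynamic low-diameter decompositions. STOC 2019. arXiv:1804.04928.
- **[FGH21]** S. Forster, G. Goranci, M. Henzinger. Dynamic maintenance of low-stretch probabilistic tree embeddings with applications. SODA 2021. arXiv:2004.10319.
- **[Fre81]** M. L. Fredman. A lower bound on the complexity of orthogonal range queries. J. ACM, 1981.
- **[HKNS15]** M. Henzinger, S. Krinninger, D. Nanongkai, T. Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. STOC 2015.
- **[HLS24]** B. Haeupler, Y. Long, T. Saranurak. Dynamic deterministic constant-approximate distance oracles with $n^\epsilon$ worst-case update time. FOCS 2024.
- **[KKP93]** D. R. Karger, D. Koller, S. J. Phillips. Finding the hidden path: time bounds for all-pairs shortest paths. SIAM J. Comput., 1993.
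- **[KMP24]** R. Kyng, S. Meierhans, M. Probst Gutenberg. A dynamic shortest paths toolbox: low-congestion vertex sparsifiers and their applications. STOC 2024. arXiv:2311.06402.
- **[MPY26]** S. Meierhans, M. Probst Gutenberg, Y.-C. Yeh. Dynamic connectivity, minimum spanning tree, and 2-edge connectivity with polylogarithmic worst-case update time. arXiv:2610.00491, 2026.
- **[PD06]** M. Pătraşcu, E. D. Demaine. Logarithmic lower bounds in the cell-probe model. SIAM J. Comput., 2006.
- **[Yao85]** A. C. Yao. On the complexity of maintaining partial sums. SIAM J. Comput., 1985.

## A. State-of-the-Art for Dynamic Paths in Trees

The table lists upper bounds for polynomially bounded edge lengths, followed by our lower bounds.

| Reference | Object | Stretch | Update time or recourse | Adversary |
|---|---|---|---|---|
| [FGH21] | tree embedding (not a subgraph) | $n^{o(1)}$ in expectation | $n^{o(1)}$ | oblivious |
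| [KMP24] | low-diameter tree | $m^{o(1)}$ | $m^{o(1)}$ | deterministic |
| [CKL+24] | min-ratio cycle | $m^{o(1)}$ | $m^{o(1)}$ | deterministic |
| Theorem 1.4 | all three problems | needs $2^{\Omega(\log n/(\log\log n)^2)}$ | if polylogarithmic | adaptive |
| Theorem 1.4 | all three problems | if polylogarithmic | needs $2^{\Omega(\sqrt{\log n/\log\log n})}$ | adaptive |
| Theorem 1.4 | all three problems | if constant | needs $2^{\log^{\Omega(1)}n}$ | oblivious |

## B. Proof of Lemma 2.1

**Size:** A gadget of level $i$ has $(2p)^k$ leaves, and hence
$$S_i=(2p)^kp^2=2^{k^2/2+2k}\le2^{3k^2/2}$$
slots. Since $M_i=\prod_{j>i}S_j$, the bound on $M_i$ follows.

The gadget has fewer than $2(2p)^k$ boxes, each contributing at most $4p$ vertices and $2p$ connectors. Apart from its own ports and the insides of its slots, it therefore has at most $4S_i$ vertices and $4S_i$ edges. Let $\Pi=\prod_iS_i$. The total number of slots is $\sum_iM_iS_i\le2\Pi$. So $G$ has at most $2+8\Pi$ vertices and $9\Pi$ edges. All three quantities are at most $10\Pi\le2^{3\sum_ik_i^2}$.

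**Diameter:** Let $D_0=1$ and $D_i=2^{k_i}(D_{i-1}+4)$. We show by induction that the ports of a gadget of level $i$ are at distance at most $D_i$.

Put $\Lambda_h=2^h(D_{i-1}+4)$. In a box of height $h$, following a lane joins any left port to any right port by a walk of length at most $\Lambda_h-2$. This holds for $h=0$, and the inductive step is $2(\Lambda_{h-1}-2)+2=\Lambda_h-2$. Adding the two connectors of the gadget gives $\Lambda_k=D_i$. It also follows that any two ports of a box of height $h$ are at distance at most $2\Lambda_h-4$.

Let $\rho_i$ be the largest distance from a vertex of a gadget of level $i$ to the nearer of its ports, so $\rho_0=0$. From inside a slot, we reach a port of its leaf in at most $\rho_{i-1}+1$ steps. From any port of a box of height $h$, we reach a port of the enclosing box (or of the gadget, if $h=k$) in at most $2\Lambda_h-3$ steps, since some port of the box carries a connector leading there. Hence
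$$\rho_i\ \le\ \rho_{i-1}+1+\sum_{h=0}^k(2\Lambda_h-3)\ \le\ \rho_{i-1}+4D_i.$$
Since $D_i\ge4D_{i-1}$, we get $\rho_L\le6D_L$. The pendant vertices are also within this distance of $s$. Finally,
$$\frac{D_L}{K}=1+4\sum_{i=0}^{L-1}2^{-(k_1+\dots+k_i)}\le1+\frac{16}3<7.$$
Thus $G$ is connected and $\mathrm{diam}(G)\le2\cdot6D_L+D_L\le100K$. ∎
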